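\documentclass[a4paper]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb, mathtools, enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\divx}{\mathop{\mathrm{div}}}
\newcommand{\esssup}{\mathop{\mathrm{ess~sup}}}
\newcommand{\essinf}{\mathop{\mathrm{ess~inf}}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\Ln}{{\mathcal L}^{n}}
\newcommand{\ip}[2]{\langle #1\mid #2\rangle}
\newcommand{\lu}{\underline{u}}
\newcommand{\uu}{\overline{u}}
\title{Non-differentiable solutions to singular elliptic equations involving crystalline one-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We study equations driven by the sum of \(p\)-Laplacian and the one-Laplacian associated with a norm. For smooth norms, weak solutions are known to be continuously differentiable. We prove that this fails for crystalline norms, for every \(1<p<\infty\) and in every dimension \(n\ge 4\). It fails for the maximum norm when \(n\ge 6\), and for the maximum of the absolute values of finitely many generic linear forms when \(n\ge 12\). The singularities arise from smooth boundary data, and no small bounded external force removes them. With the same boundary data, the gradient flow becomes singular in finite time from every bounded initial datum. The proof uses two ordered barriers, which are the lower and upper values of a max-min problem. We also show that for an arbitrary norm, solutions are locally Lipschitz and their gradients are continuous outside a set of \((n-2)\)-dimensional Hausdorff measure zero. Hence Lipschitz continuity is the optimal everywhere regularity in this class of equations when \(n\ge 4\).
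\end{abstract}

\section{Introduction and main theorem}\label{Sect Intro}
Throughout the paper, \(\Omega\subset\R^{n}\) is a bounded Lipschitz domain containing the origin, \(1<p<\infty\), and \(f\in L^{q}(\Omega)\) with \(2\le n<q\le\infty\). Given a norm \(\Psi\) on \(\R^{n}\), we ask whether solutions to
\begin{equation}\label{model eq}
-\divx\partial\Psi(\nabla u)-\divx\left(\lvert\nabla u\rvert^{p-2}\nabla u\right)\ni f\quad\textrm{in }\Omega
\end{equation}
are continuously differentiable. Here \(\partial\Psi\) is the subdifferential of \(\Psi\). Our arguments apply equally to
\begin{equation}\label{general eq}
-\divx\partial\Psi(\nabla u)-\divx\nabla E_{p}(\nabla u)\ni f\quad\textrm{in }\Omega,
\end{equation}
where \(E_{p}\) behaves like \(\lvert z\rvert^{p}/p\), and to the corresponding parabolic equation.

\subsection{Typical examples and our result}\label{Subsect typical}
Solutions to (\ref{model eq}) are the minimizers of
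\[\int_{\Omega}\Psi(\nabla u)\,dx+\frac{1}{p}\int_{\Omega}\lvert\nabla u\rvert^{p}\,dx-\int_{\Omega}fu\,dx.\]
For \(\Psi(z)=\beta\lvert z\rvert\), this is the energy of a crystal surface (\(p=3\)) or of a Bingham flow in a pipe (\(p=2\)). In this case Tsubouchi \cite{T21} proved local Lipschitz bounds, and asked whether the gradient is H\"{o}lder continuous. He later proved that solutions are \(C^{1}\) in every dimension, whenever \(\Psi\) is of class \(C^{2,\,\alpha}\) away from the origin \cite{T24}. These results suggest that \(p\)-Laplacian always dominates one-Laplacian as far as continuity of the gradient is concerned.

They leave out the \textit{crystalline} norms, those whose unit balls are polytopes. Such norms are the standard model for faceted crystals \cite{Taylor}. They are not differentiable along a finite union of \((n-1)\)-dimensional cones, which we call \textit{walls}. Thus (\ref{model eq}) is singular not only on the facet \(\{\nabla u=0\}\), but wherever \(\nabla u\) lies on a wall. Theorem \ref{Thm examples} shows that the walls destroy differentiability. We set
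\[\Psi_{\ast}(z)\coloneqq\max\{\,\lvert z_{1}\rvert,\,\lvert z_{2}\rvert,\,\lvert z_{1}+z_{2}\rvert,\,\lvert z_{3}\rvert,\,\lvert z_{4}\rvert,\,\lvert z_{3}+z_{4}\rvert\,\},\qquad\lvert z\rvert_{\infty}\coloneqq\max_{1\le k\le n}\lvert z_{k}\rvert.\]

\begin{theorem}\label{Thm examples}
Let \(1<p<\infty\), and let \(\Psi\) be one of the following norms.
\begin{enumerate}[\upshape (a)]
\item \(n\ge 4\) and \(\Psi(z)=\max\{\,\Psi_{\ast}(z),\,\lvert z\rvert_{\infty}\,\}\).
\item \(n\ge 6\) and \(\Psi(z)=\lvert z\rvert_{\infty}\).
\item \(n\ge 12\) and \(\Psi(z)=\max_{1\le k\le N}\lvert\ip{a_{k}}{z}\rvert\), where \(N\ge n\) is arbitrary and \((a_{1},\,\dots,\,a_{N})\) lies outside a proper algebraic subset of \((\R^{n})^{N}\).
\end{enumerate}
Then there exist \(g\in C^{\infty}(\R^{n})\) and \(\kappa>0\) such that, for every \(f\) with \(\lVert f\rVert_{L^{\infty}(\Omega)}\le\kappa\), the weak solution to (\ref{model eq}) with \(u=g\) on \(\partial\Omega\) is not differentiable at the origin. In the cases {\upshape (a)} and {\upshape (b)}, it is not differentiable at any point of an \((n-4)\)-dimensional disc.
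\end{theorem}

For instance, the uniformly convex functional
\[\int_{B_{1}}\left(\max_{1\le k\le 6}\lvert\partial_{x_{k}}u\rvert+\frac{1}{2}\lvert\nabla u\rvert^{2}\right)dx\]
on the unit ball of \(\R^{6}\) has a minimizer with smooth boundary values that is not \(C^{1}\).

\subsection{Our strategy}\label{Subsect strategy}
Since the equation is given in advance, we cannot expect a formula for a singular solution. We trap the solution between two barriers of the form
\begin{equation}\label{barriers}
\lu(x)\coloneqq\max_{i}\,\min_{z\in K_{i}}\ip{z}{x},\qquad\uu(x)\coloneqq\min_{j}\,\max_{z\in K_{j}^{\prime}}\ip{z}{x},
\end{equation}
where \(K_{1},\,K_{2},\,K_{3}\) and \(K_{1}^{\prime},\,K_{2}^{\prime},\,K_{3}^{\prime}\) are compact convex sets. If every \(K_{i}\) meets every \(K_{j}^{\prime}\), then \(\lu\le\uu\). If the sets \(K_{i}\) are disjoint, then no function between \(\lu\) and \(\uu\) is differentiable at the origin.

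The function \(\min_{K_{i}}\ip{z}{x}\) is concave, so it can never be a strict subsolution of a smooth equation of this type. The key observation is that this changes when \(K_{i}\) lies on a wall. Then \(\partial\Psi\) contains one fixed segment at all points of \(K_{i}\). We may let the vector field \(Z\in\partial\Psi(\nabla\lu)\) run through this segment so that \(\divx Z\ge c/\lvert x\rvert\). If moreover \(K_{i}\) is an intersection of balls in the hyperplane of the wall, then \(\Delta_{p}(\lambda\lu)\ge-C\lambda^{p-1}/\lvert x\rvert\). Therefore \(\lambda\lu\) is a strict subsolution for small \(\lambda>0\).

Both inequalities break down near the line normal to the wall. This is harmless if the hyperplane containing \(K_{i}\) strictly separates the other two sets, because the maximum in (\ref{barriers}) is then attained by another index near that line. The problem is thus reduced to finding a finite configuration of walls.

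\subsection{General results}\label{Subsect general}
We assume that \(E_{p}\in C^{1}(\R^{n})\cap C^{2}(\R^{n}\setminus\{0\})\) satisfies \(E_{p}(0)=0\), \(\nabla E_{p}(0)=0\) and
\begin{equation}\label{Ep}
c_{1}\lvert z\rvert^{p-2}\lvert\zeta\rvert^{2}\le\ip{\nabla^{2}E_{p}(z)\zeta}{\zeta}\le c_{2}\lvert z\rvert^{p-2}\lvert\zeta\rvert^{2}\quad\textrm{for all }z\neq 0,\ \zeta\in\R^{n},
\end{equation}
with constants \(0<c_{1}\le c_{2}<\infty\). For a finite set \(\W\subset\R^{n}\), we consider
\begin{equation}\label{crystalline}
\Psi(z)=\max_{a\in\W}\ip{a}{z},\qquad\W(z)\coloneqq\{a\in\W\mid\ip{a}{z}=\Psi(z)\}.
\end{equation}
Then \(\partial\Psi(z)\) is the convex hull of \(\W(z)\). From now on, the indices \(i,\,j\in\{1,\,2,\,3\}\) are read modulo \(3\).

\begin{definition}\label{Def linked}
A function \(\Psi\) of the form (\ref{crystalline}) is called linked when there are twelve distinct vectors \(a_{i}^{\pm},\,b_{j}^{\pm}\in\W\) and nine points \(P_{ij}\in\R^{n}\) such that, for all \(i,\,j\) and both signs,
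\begin{equation}\label{L1}
\W(P_{ij})=\{\,a_{i}^{+},\,a_{i}^{-},\,b_{j}^{+},\,b_{j}^{-}\,\},
\end{equation}
\begin{equation}\label{L2}
\pm\ip{a_{i}^{+}-a_{i}^{-}}{P_{i\pm 1,\,j}}>0,\qquad\pm\ip{b_{j}^{+}-b_{j}^{-}}{P_{i,\,j\pm 1}}>0.
\end{equation}
We denote by \(S\) the orthogonal complement of the linear span of the points \(P_{ij}\).
\end{definition}

Our main theorem also treats the gradient flow
\begin{equation}\label{flow}
\partial_{t}u-\divx\partial\Psi(\nabla u)-\divx\nabla E_{p}(\nabla u)\ni f\quad\textrm{in }\Omega\times(0,\,\infty).
\end{equation}

\begin{theorem}\label{Thm main}
Let \(\Psi\) be a linked crystalline norm. Then there exist \(g\in C^{\infty}(\R^{n})\) and \(\lambda_{0},\,\kappa,\,\rho>0\) such that the following hold whenever \(0<\lambda\le\lambda_{0}\) and \(\lVert f\rVert_{L^{\infty}(\Omega)}\le\kappa\).
\begin{enumerate}[\upshape (i)]
\item The weak solution to (\ref{general eq}) with \(u=\lambda g\) on \(\partial\Omega\) is not differentiable at any point of \(S\cap B_{\rho}\).
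\item Let \(u\) solve (\ref{flow}) with \(u=\lambda g\) on \(\partial\Omega\) and with any initial datum \(u_{0}\in L^{\infty}(\Omega)\). Then there is \(T<\infty\) such that, for every \(t\ge T\), \(u(\,\cdot\,,\,t)\) is not differentiable at any point of \(S\cap B_{\rho}\).
\item Equation (\ref{general eq}) with \(f=0\) has a solution in \(\R^{n}\) that is globally Lipschitz, positively one-homogeneous and not linear.
\end{enumerate}
\end{theorem}

In (ii) we may take the smooth initial datum \(u_{0}=\lambda g\). Theorem \ref{Thm examples} follows from (i), since the three kinds of norms listed there are linked. The same barriers show that an arbitrarily weak crystalline anisotropy suffices.

\begin{corollary}\label{Cor perturbation}
Let \(n\ge 5\), and let \(\Psi_{0}\) be a norm of class \(C^{2}\) near \(e_{n}=(0,\,\dots,\,0,\,1)\), for example the Euclidean norm. Then for every \(\delta>0\), the conclusions {\upshape (i)}--{\upshape (ii)} of Theorem \ref{Thm main} hold for \(\Psi=\Psi_{0}+\delta\Psi_{\ast}\), with \(S=\{x_{1}=\dots=x_{4}=0\}\). Consequently, the crystalline norms for which \(C^{1}\)-regularity fails are dense among all norms on \(\R^{n}\).
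\end{corollary}

Finally we record the regularity that survives for an arbitrary norm. For a locally Lipschitz function \(u\), let \(\Sigma(u)\) be the set of points \(y\) such that the essential oscillation of \(\nabla u\) over \(B_{r}(y)\) does not tend to \(0\) as \(r\to 0\). The function \(u\) is differentiable at every point outside \(\Sigma(u)\).

\begin{theorem}\label{Thm positive}
Let \(\Psi\) be any norm with \(\Psi(z)\le\beta\lvert z\rvert\), and let \(u\) be a weak solution to (\ref{general eq}). Then
\begin{equation}\label{Lipschitz}
\lVert\nabla u\rVert_{L^{\infty}(B_{\theta R})}\le C(n,\,p,\,q,\,\beta,\,c_{1},\,c_{2},\,\theta)\left(1+\lVert f\rVert_{L^{q}(B_{R})}^{1/(p-1)}+R^{-n/p}\lVert\nabla u\rVert_{L^{p}(B_{R})}\right)
\end{equation}
for all concentric balls \(B_{\theta R}\subset B_{R}\Subset\Omega\) with \(R\le 1\) and \(0<\theta<1\). Moreover \({\mathcal H}^{n-2}(\Sigma(u))=0\). In particular, \(u\in C^{1}(\Omega)\) when \(n=2\).
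\end{theorem}

Thus \(C^{1}\)-regularity holds for all norms when \(n=2\), and fails for some when \(n\ge 4\). We do not settle the case \(n=3\), nor that of the norm \(\sum_{k}\lvert z_{k}\rvert\) (see Remark \ref{Rmk scope}). We also do not claim that the singularities survive arbitrary small changes of the boundary data.

\subsection{Literature overview}\label{Subsect literature}
For the Euclidean norm, (\ref{Lipschitz}) is the main result of \cite{T21}, and a sharper form follows from the work of Beck and Mingione \cite{BM}. Continuity of the gradient was proved by Giga and Tsubouchi \cite{GT} for convex solutions, and by Tsubouchi for general solutions \cite{T24} and for parabolic equations \cite{Tpar}. Related results for very degenerate equations are due to Colombo and Figalli \cite{CF}. The papers \cite{GT,T24,Tpar} allow an anisotropic density \(\Psi\), but require it to be at least \(C^{2}\) away from the origin. Our results show that a smoothness assumption on \(\Psi\) cannot be dropped from the theorems on general solutions, in either the elliptic or the parabolic case.

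The question whether Lipschitz minimizers of strictly convex scalar functionals are \(C^{1}\) was studied by De Silva and Savin \cite{DS}, who obtained positive results in the plane. The closest earlier work to ours is that of Mooney \cite{M20}, who gave the first counterexample (see also the survey \cite{Msurvey}). He starts from a one-homogeneous function on \(\R^{4}\), and constructs for it a strictly convex integrand whose Hessian degenerates on a Clifford torus. So the existence of singular scalar minimizers in dimension four is due to him. What is new here is that singularities occur for prescribed elementary functionals, and for generic ones in the sense of Theorem \ref{Thm examples} (c). They are also insensitive to \(E_{p}\) and \(f\), and are created by the flow. Our norm \(\Psi_{\ast}\) imitates the splitting \(\R^{4}=\R^{2}\times\R^{2}\) used by Mooney and, earlier, in Morgan's anisotropic minimizing cone \cite{Morgan}. The use of ordered barriers to produce a counterexample goes back to Bombieri, De Giorgi and Giusti \cite{BDG}.

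Theorem \ref{Thm positive} is a complement, and its proof combines known ideas. Lipschitz bounds without an upper bound on the Hessian of the integrand go back to Fonseca and Fusco \cite{FF}. Energy estimates that use only a lower bound on the Hessian appear in \cite{DS}, to which the planar statement with \(f=0\) is essentially due.

\subsection{Organization of the paper}
Section \ref{Sect weak} defines weak solutions and gives a comparison lemma. Section \ref{Sect barriers} constructs the barriers (Proposition \ref{Prop barriers}). Section \ref{Sect singular} proves Theorems \ref{Thm examples}--\ref{Thm main} and Corollary \ref{Cor perturbation}. Section \ref{Sect positive}, which is independent of Sections \ref{Sect barriers}--\ref{Sect singular}, proves Theorem \ref{Thm positive}. Two elementary lemmas are proved in Appendix.

\section{Definition and basic properties of weak solutions}\label{Sect weak}
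We write \(F\coloneqq\Psi+E_{p}\), and use the notion of solution from \cite{T21,T24}.
\begin{definition}
A function \(u\in W^{1,\,p}(\Omega)\) is a weak solution to (\ref{general eq}) if there is \(Z\in L^{\infty}(\Omega,\,\R^{n})\) such that \(Z\in\partial\Psi(\nabla u)\) a.e. and
\begin{equation}\label{weak form}
\int_{\Omega}\ip{Z+\nabla E_{p}(\nabla u)}{\nabla\phi}\,dx=\int_{\Omega}f\phi\,dx\quad\textrm{for all }\phi\in W_{0}^{1,\,p}(\Omega).
\end{equation}
\end{definition}
By the subdifferential calculus for continuous convex functionals \cite{ET}, this is equivalent to
\begin{equation}\label{var ineq}
\int_{\Omega}f\phi\,dx\le\int_{\Omega}\left[F(\nabla u+\nabla\phi)-F(\nabla u)\right]dx\quad\textrm{for all }\phi\in W_{0}^{1,\,p}(\Omega).
\end{equation}
Hence, for every Lipschitz function \(g\), the direct method and strict convexity give a unique weak solution in \(g+W_{0}^{1,\,p}(\Omega)\).

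We understand (\ref{flow}) as the gradient flow in \(L^{2}(\Omega)\) \cite[Chapter III]{Brezis}. For \(u_{0},\,f\in L^{2}(\Omega)\), there is a unique
\[u\in C([0,\,\infty);\,L^{2}(\Omega))\cap W_{\mathrm{loc}}^{1,\,2}((0,\,\infty);\,L^{2}(\Omega))\]
with \(u(0)=u_{0}\) and the following property. For a.e. \(t>0\), we have \(u(t)\in g+W_{0}^{1,\,p}(\Omega)\), and (\ref{var ineq}) holds with \(f-\partial_{t}u\) in place of \(f\), for all \(\phi\in W_{0}^{1,\,p}(\Omega)\cap L^{2}(\Omega)\).

\begin{lemma}\label{Lem comparison}
Let \(\kappa>0\) and \(\lvert f\rvert\le\kappa\). Let \(v\) be a Lipschitz function with \(v\le g\) on \(\partial\Omega\). Assume that some \(\sigma\in L^{\infty}(\Omega,\,\R^{n})\) satisfies \(\sigma\in\partial F(\nabla v)\) a.e., and \(\divx\sigma\ge 2\kappa\) in the sense of distributions. Then the solution to (\ref{general eq}) with boundary datum \(g\) satisfies \(u\ge v\). The solution to (\ref{flow}) satisfies \(u(t)\ge v\) for all \(t\ge\lVert u_{0}-v\rVert_{L^{\infty}(\Omega)}/\kappa\).

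If instead \(v\ge g\) on \(\partial\Omega\) and \(\divx\sigma\le-2\kappa\), then the same statements hold with \(u\le v\) and \(u(t)\le v\).
\end{lemma}
\begin{proof}
For \(w\in g+W_{0}^{1,\,p}(\Omega)\) and a constant \(s\ge 0\), the function \(\phi\coloneqq(v-s-w)_{+}\) belongs to \(W_{0}^{1,\,p}(\Omega)\). The subgradient inequality gives
\begin{align}\label{comparison ineq}
\int_{\Omega}\left[F(\nabla w+\nabla\phi)-F(\nabla w)\right]dx&=\int_{\{\phi>0\}}\left[F(\nabla v)-F(\nabla w)\right]dx\nonumber\\
&\le\int_{\Omega}\ip{\sigma}{\nabla\phi}\,dx\le-2\kappa\int_{\Omega}\phi\,dx.
\end{align}
In the elliptic case, take \(w=u\) and \(s=0\). Then (\ref{var ineq}) and (\ref{comparison ineq}) yield \(\kappa\int\phi\,dx\le 0\), so \(\phi=0\).

In the parabolic case, take \(w=u(t)\) and \(s(t)\coloneqq(\lVert u_{0}-v\rVert_{L^{\infty}}-\kappa t)_{+}\). We obtain \(\int\phi\,\partial_{t}u\,dx\ge\kappa\int\phi\,dx\), and therefore
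\[\frac{1}{2}\frac{d}{dt}\int_{\Omega}\phi^{2}\,dx=\int_{\Omega}(-s^{\prime}-\partial_{t}u)\phi\,dx\le 0\quad\textrm{for a.e. }t>0.\]
Since \(\phi=0\) at \(t=0\), it vanishes for all \(t\). The last statement follows in the same way with \(\phi\coloneqq-(w-v-s)_{+}\).
\end{proof}

\section{Construction of barriers}\label{Sect barriers}
In this section \(\Psi\) is any linked function of the form (\ref{crystalline}), not necessarily a norm. Inequalities for divergences are meant in the sense of distributions in \(\R^{n}\).

\begin{proposition}\label{Prop barriers}
There exist positively one-homogeneous Lipschitz functions \(\lu\le\uu\) on \(\R^{n}\), a compact set \(K\subset\R^{n}\setminus\{0\}\) containing \(\nabla\lu\) and \(\nabla\uu\) a.e., and constants \(c_{0},\,C_{0}>0\) with the following properties.
\begin{enumerate}[\upshape (a)]
\item No linear function \(\ell\) satisfies \(\lu\le\ell\) in \(\R^{n}\).
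\item There are bounded measurable vector fields \(\underline{Z}\in\partial\Psi(\nabla\lu)\) and \(\overline{Z}\in\partial\Psi(\nabla\uu)\) such that
\[\divx\underline{Z}\ge\frac{c_{0}}{\lvert x\rvert},\qquad\divx\overline{Z}\le-\frac{c_{0}}{\lvert x\rvert}.\]
\item If \(G\colon\R^{n}\to\R\) is convex and of class \(C^{2}\) near \(K\), then
\[\divx\nabla G(\nabla\lu)\ge-\frac{C_{0}}{\lvert x\rvert}\max_{K}\lvert\nabla^{2}G\rvert,\qquad\divx\nabla G(\nabla\uu)\le\frac{C_{0}}{\lvert x\rvert}\max_{K}\lvert\nabla^{2}G\rvert.\]
\item Every \(x_{0}\neq 0\) has a neighborhood in which \(\lu\le\ell\le\uu\), where \(\ell\) is either a constant or one of the functions \(\ip{P_{ij}}{x}\).
\end{enumerate}
\end{proposition}

\subsection{Convex sets on the walls}
We set
\[\tau_{i}\coloneqq a_{i}^{+}-a_{i}^{-},\qquad H_{i}\coloneqq\{z\in\R^{n}\mid\ip{\tau_{i}}{z}=0\},\]
and let \(\pi_{i}\) be the orthogonal projection onto \(H_{i}\). By (\ref{L1}), the points \(P_{i1},\,P_{i2},\,P_{i3}\) lie in \(H_{i}\). The linear form \(\ip{a_{i}^{+}-b_{j}^{+}}{\cdot\,}\) vanishes at \(P_{ij}\) and is positive at the other two points. So the three points generate a convex cone with three distinct extreme rays. It follows that
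\begin{equation}\label{dimension}
\dim H_{i}=n-1\ge 3.
\end{equation}

\begin{lemma}\label{Lem lens}
There are sets \(K_{i}\subset H_{i}\), each an intersection of finitely many closed balls of \(H_{i}\), such that for all \(i,\,j\),
\begin{equation}\label{lens1}
P_{ij}\in K_{i},\qquad a_{i}^{+},\,a_{i}^{-}\in\W(z)\quad\textrm{for all }z\in K_{i},
\end{equation}
\begin{equation}\label{lens2}
\pm\ip{\tau_{i}}{z}>0\quad\textrm{for all }z\in K_{i\pm 1}.
\end{equation}
\end{lemma}
\begin{proof}
Fix \(i\), and consider the following finitely many linear forms on \(H_{i}\):
\[\ip{a_{i}^{+}-a}{\cdot\,}\quad\left(a\in\W\setminus\{a_{i}^{+},\,a_{i}^{-}\}\right),\qquad\ip{\tau_{i-1}}{\cdot\,},\qquad-\ip{\tau_{i+1}}{\cdot\,}.\]
The last two are positive at \(P_{i1},\,P_{i2},\,P_{i3}\) by (\ref{L2}). By (\ref{L1}), a form of the first kind is nonnegative at \(P_{ij}\), and vanishes there only if \(a\in\{b_{j}^{+},\,b_{j}^{-}\}\). This happens for at most one \(j\).

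Let \(l\) be one of these forms, and let \(e\in H_{i}\) be the unit vector in the direction of its gradient. If \(l\) vanishes at one of the three points, we call that point \(Q\). Otherwise we take any \(Q\in H_{i}\) with \(0<l(Q)<\min_{j}l(P_{ij})\). In both cases \(l(P_{ij})>l(Q)\) unless \(P_{ij}=Q\). Hence for large \(R\), the closed ball of \(H_{i}\) with center \(Q+Re\) and radius \(R\) contains all three points. On this ball we have \(l\ge l(Q)\).

Let \(K_{i}\) be the intersection of these balls, one for each form. Then the forms of the first kind are nonnegative on \(K_{i}\), and the last two are positive. This proves (\ref{lens1})--(\ref{lens2}).
\end{proof}

By (\ref{lens2}), the sets \(K_{i}\) are pairwise disjoint and do not contain the origin. Definition \ref{Def linked} is symmetric in the two families of vectors. Thus we also obtain sets \(K_{j}^{\prime}\ni P_{1j},\,P_{2j},\,P_{3j}\) having the same properties with respect to \(b_{j}^{\pm}\). We let \(K\) be the union of the six sets, and define
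\[\mu_{i}(x)\coloneqq\min_{z\in K_{i}}\ip{z}{x},\quad\mu_{j}^{\prime}(x)\coloneqq\max_{z\in K_{j}^{\prime}}\ip{z}{x},\quad\lu\coloneqq\max_{i}\mu_{i},\quad\uu\coloneqq\min_{j}\mu_{j}^{\prime}.\]
By Lemma \ref{Lem support} in Appendix, if \(\pi_{i}x\neq 0\), then the minimum defining \(\mu_{i}(x)\) is attained only at the point \(\nabla\mu_{i}(x)\in K_{i}\). Moreover, \(\nabla\mu_{i}\) is locally Lipschitz away from the line \(\R\tau_{i}\), and
\begin{equation}\label{Hessian}
\lvert\nabla^{2}\mu_{i}(x)\rvert\le\frac{C}{\lvert\pi_{i}x\rvert}\quad\textrm{for a.e. }x\in\R^{n}.
\end{equation}
By (\ref{dimension}), the right hand side is locally integrable, and the line has codimension at least three. Since \(\nabla\mu_{i}\) is bounded, we conclude that \(\nabla\mu_{i}\in W_{\mathrm{loc}}^{1,\,1}(\R^{n},\,\R^{n})\).

\subsection{Proof of Proposition \ref{Prop barriers}}
\begin{proof}
We divide the proof into four steps. Let \(D_{i}\) denote the closed cone \(\{\mu_{i}=\lu\}\).

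\underline{Step 1}. Since \(P_{ij}\in K_{i}\cap K_{j}^{\prime}\), we have
\begin{equation}\label{order}
\mu_{i}(x)\le\ip{P_{ij}}{x}\le\mu_{j}^{\prime}(x)\quad\textrm{for all }i,\,j\textrm{ and }x\in\R^{n}.
\end{equation}
Hence \(\lu\le\uu\). If \(\mu_{i}(x)\le\ip{P}{x}\) for all \(x\), then \(P\in K_{i}\) by the separation theorem. Since the sets \(K_{i}\) are disjoint, (a) follows.

By (\ref{lens2}), we have \(\mu_{i}(\pm\tau_{i})=0<\mu_{i\pm 1}(\pm\tau_{i})\). Thus \(D_{i}\) meets the line \(\R\tau_{i}\) only at the origin. By compactness there is \(\gamma>0\) such that
\begin{equation}\label{active}
\lvert\pi_{i}x\rvert\ge\gamma\lvert x\rvert\quad\textrm{for all }x\in D_{i}.
\end{equation}
For \(i\neq k\), we have \(\nabla\mu_{i}=\nabla\mu_{k}\) a.e. in \(\{\mu_{i}=\mu_{k}\}\), whereas \(K_{i}\cap K_{k}=\emptyset\). So this set is null. Hence \(D_{1},\,D_{2},\,D_{3}\) partition \(\R^{n}\) up to a null set, and \(\nabla\lu=\nabla\mu_{i}\in K\) a.e. in \(D_{i}\).

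\underline{Step 2}. Let \(\Phi\colon\R^{n}\to\R\) be convex, and let \(\sigma_{i}\in W_{\mathrm{loc}}^{1,\,1}\cap L^{\infty}\) be vector fields with \(\sigma_{i}\in\partial\Phi(\nabla\mu_{i})\) a.e. in \(\R^{n}\). We claim that
\begin{equation}\label{gluing}
\divx\left(\sum_{i}{\mathbf 1}_{D_{i}}\sigma_{i}\right)\ge\sum_{i}{\mathbf 1}_{D_{i}}\divx\sigma_{i}.
\end{equation}
For \(m>0\), set \(\omega_{i}\coloneqq e^{m\mu_{i}}/\sum_{k}e^{m\mu_{k}}\). Then \(\nabla\omega_{i}=m\sum_{k}\omega_{i}\omega_{k}(\nabla\mu_{i}-\nabla\mu_{k})\), and therefore
\[\divx\left(\sum_{i}\omega_{i}\sigma_{i}\right)=\sum_{i}\omega_{i}\divx\sigma_{i}+\frac{m}{2}\sum_{i,\,k}\omega_{i}\omega_{k}\ip{\sigma_{i}-\sigma_{k}}{\nabla\mu_{i}-\nabla\mu_{k}}.\]
The last sum is nonnegative because \(\partial\Phi\) is monotone. As \(m\to\infty\), we have \(\omega_{i}\to{\mathbf 1}_{D_{i}}\) a.e. The dominated convergence theorem gives (\ref{gluing}).

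\underline{Step 3}. We prove (b) and (c). Define
\[Z_{i}(x)\coloneqq\frac{a_{i}^{+}+a_{i}^{-}}{2}+\frac{\ip{\tau_{i}}{x}}{\lvert\tau_{i}\rvert\lvert x\rvert}\cdot\frac{\tau_{i}}{2}.\]
This field belongs to \(W_{\mathrm{loc}}^{1,\,1}\), and takes its values in the segment joining \(a_{i}^{-}\) and \(a_{i}^{+}\). Hence \(Z_{i}\in\partial\Psi(\nabla\mu_{i})\) by (\ref{lens1}). A direct computation and (\ref{active}) give
\[\divx Z_{i}=\frac{\lvert\tau_{i}\rvert}{2}\cdot\frac{\lvert\pi_{i}x\rvert^{2}}{\lvert x\rvert^{3}}\ge\frac{\gamma^{2}\lvert\tau_{i}\rvert}{2\lvert x\rvert}\quad\textrm{in }D_{i}\setminus\{0\}.\]
By (\ref{gluing}) with \(\Phi=\Psi\), the field \(\underline{Z}\coloneqq\sum_{i}{\mathbf 1}_{D_{i}}Z_{i}\) satisfies the first inequality in (b).

Next take \(\Phi=G\) and \(\sigma_{i}\coloneqq\nabla G(\nabla\mu_{i})\). By (\ref{Hessian}) and (\ref{active}),
\[\lvert\divx\sigma_{i}\rvert\le\frac{C}{\gamma\lvert x\rvert}\max_{K}\lvert\nabla^{2}G\rvert\quad\textrm{a.e. in }D_{i}.\]
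So (\ref{gluing}) gives the first inequality in (c).

The same arguments apply to \(v(x)\coloneqq\max_{j}\min_{z\in K_{j}^{\prime}}\ip{z}{x}\). We have \(\uu(x)=-v(-x)\), and hence \(\nabla\uu(x)=\nabla v(-x)\). Replacing a vector field \(\sigma(x)\) by \(\sigma(-x)\) reverses the sign of its divergence. This proves the inequalities for \(\uu\).

\underline{Step 4}. We prove (d). If \(\lu(x_{0})<\uu(x_{0})\), a constant will do. Suppose that \(\lu(x_{0})=\uu(x_{0})\), and let
\[I\coloneqq\{i\mid\mu_{i}(x_{0})=\lu(x_{0})\},\qquad J\coloneqq\{j\mid\mu_{j}^{\prime}(x_{0})=\uu(x_{0})\}.\]
For \(i\in I\) and \(j\in J\), both inequalities in (\ref{order}) are equalities at \(x_{0}\). Thus \(P_{ij}\) minimizes \(\ip{\,\cdot}{x_{0}}\) over \(K_{i}\). This minimizer is unique, since \(\pi_{i}x_{0}\neq 0\) by (\ref{active}). The nine points \(P_{ij}\) are distinct by (\ref{L1}), so \(J\) has a single element \(j\). By symmetry, \(I\) has a single element \(i\). Hence \(\lu=\mu_{i}\) and \(\uu=\mu_{j}^{\prime}\) near \(x_{0}\), and (d) follows from (\ref{order}).
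\end{proof}

\section{Singular solutions}\label{Sect singular}
\subsection{Proofs of Theorem \ref{Thm main} and Corollary \ref{Cor perturbation}}
\begin{proof}[Proof of Theorem \ref{Thm main}]
We first choose the boundary datum. By Proposition \ref{Prop barriers} (d), we can cover \(\partial\Omega\) by finitely many balls \(B_{r_{m}}(x_{m})\) such that \(\lu\le\ell_{m}\le\uu\) in \(B_{2r_{m}}(x_{m})\). Each function \(\ell_{m}\) is invariant under translations by vectors in \(S\). Take nonnegative functions \(\chi_{m}\in C_{c}^{\infty}(B_{r_{m}}(x_{m}))\) whose sum is \(1\) on \(\partial\Omega\), and set \(g\coloneqq\sum_{m}\chi_{m}\ell_{m}\). Fix \(0<\rho\le\min_{m}r_{m}\) with \(B_{\rho}\subset\Omega\). Then
\begin{equation}\label{boundary order}
\lu(x-y)\le g(x)\le\uu(x-y)\quad\textrm{for all }x\in\partial\Omega,\ y\in S\cap B_{\rho}.
\end{equation}

We apply Proposition \ref{Prop barriers} (c) to \(G(z)\coloneqq\lambda^{-1}E_{p}(\lambda z)\). By (\ref{Ep}) and \(0\notin K\), we have \(\max_{K}\lvert\nabla^{2}G\rvert\le C\lambda^{p-1}\). Choose \(\lambda_{0}\) so that this is at most \(c_{0}/(2C_{0})\) for \(\lambda\le\lambda_{0}\). Since \(\partial\Psi(\lambda z)=\partial\Psi(z)\), we have
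\[\underline{\sigma}\coloneqq\underline{Z}+\nabla G(\nabla\lu)\in\partial F(\lambda\nabla\lu),\qquad\overline{\sigma}\coloneqq\overline{Z}+\nabla G(\nabla\uu)\in\partial F(\lambda\nabla\uu),\]
and these fields satisfy
\begin{equation}\label{strict}
\divx\underline{\sigma}\ge\frac{c_{0}}{2\lvert x\rvert},\qquad\divx\overline{\sigma}\le-\frac{c_{0}}{2\lvert x\rvert}.
\end{equation}
Set \(\kappa\coloneqq c_{0}/(4\,\mathrm{diam}\,\Omega)\), and fix \(y\in S\cap B_{\rho}\). By (\ref{boundary order})--(\ref{strict}), Lemma \ref{Lem comparison} applies to \(\lambda\lu(\,\cdot-y)\) and \(\lambda\uu(\,\cdot-y)\). Hence the solution in (i) satisfies
\begin{equation}\label{sandwich}
\lambda\lu(x-y)\le u(x)\le\lambda\uu(x-y)\quad\textrm{for a.e. }x\in\Omega.
\end{equation}
The solution in (ii) satisfies (\ref{sandwich}) at all times
\[t\ge T\coloneqq\kappa^{-1}\left(\lVert u_{0}\rVert_{L^{\infty}(\Omega)}+\lambda\,\mathrm{diam}\,\Omega\cdot\max_{z\in K}\lvert z\rvert\right).\]
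Suppose that a function satisfying (\ref{sandwich}) is differentiable at \(y\). Then \(u(y)=0\), and the homogeneity of \(\lu\) gives \(\lambda\lu(x)\le\ip{\nabla u(y)}{x}\) for all \(x\in\R^{n}\). This contradicts Proposition \ref{Prop barriers} (a), and (i)--(ii) are proved.

For (iii), let \(w\) be the solution in \(B_{1}\) with \(f=0\) and boundary datum \(\lambda\lu\). Lemma \ref{Lem comparison} gives \(\lambda\lu\le w\le\lambda\uu\). The function \(w_{R}(x)\coloneqq Rw(x/R)\) is the solution in \(B_{R}\) with boundary datum \(\lambda\lu\), and it obeys the same bounds. Let \(\sigma_{R}=Z_{R}+\nabla E_{p}(\nabla w_{R})\) be its flux, as in (\ref{weak form}).

For \(R<R^{\prime}\), we have \(w_{R}\le w_{R^{\prime}}\) on \(\partial B_{R}\). Testing both equations with \((w_{R}-w_{R^{\prime}})_{+}\) and using strict monotonicity, we get \(w_{R}\le w_{R^{\prime}}\) in \(B_{R}\). By Theorem \ref{Thm positive}, the quantity \(\lVert\nabla w_{R}\rVert_{L^{\infty}(B_{R/2})}=\lVert\nabla w\rVert_{L^{\infty}(B_{1/2})}\) is finite. Hence \(w_{R}\) converges locally uniformly, as \(R\to\infty\), to a globally Lipschitz function \(w_{\infty}\ge\lambda\lu\). The limit is positively one-homogeneous because \(w_{R}(sx)=sw_{R/s}(x)\) for \(s>0\). It is not linear by Proposition \ref{Prop barriers} (a).

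Finally, for every nonnegative \(\eta\in C_{c}^{\infty}(\R^{n})\) we have
\[\int\eta\ip{\sigma_{R}-\sigma_{R^{\prime}}}{\nabla w_{R}-\nabla w_{R^{\prime}}}\,dx=-\int(w_{R}-w_{R^{\prime}})\ip{\sigma_{R}-\sigma_{R^{\prime}}}{\nabla\eta}\,dx\to 0\]
as \(R,\,R^{\prime}\to\infty\). By the monotonicity of \(\partial\Psi\) and (\ref{Ep}), it follows that \(\nabla w_{R}\to\nabla w_{\infty}\) in \(L_{\mathrm{loc}}^{p}\). Therefore any weak\(^{\ast}\) limit point of \(Z_{R}\) belongs to \(\partial\Psi(\nabla w_{\infty})\) a.e., and we may pass to the limit in (\ref{weak form}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor perturbation}]
We check in Section \ref{Subsect examples} that \(\Psi_{\ast}\) is linked on \(\R^{n}\), with \(S=\{x_{1}=\dots=x_{4}=0\}\). Apply Proposition \ref{Prop barriers} to \(\Psi_{\ast}\), and take \(g\) as in (\ref{boundary order}). For \(L>0\), consider the convex function
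\[G(z)\coloneqq\Psi_{0}(z+Le_{n})+\lambda^{-1}E_{p}(\lambda(z+Le_{n})).\]
If \(L\) is large, then \(G\) is \(C^{2}\) near \(K\). By the homogeneity of \(\Psi_{0}\),
\[\max_{K}\lvert\nabla^{2}G\rvert\le CL^{-1}+C(L)\lambda^{p-1}.\]
We fix first \(L\) and then \(\lambda_{0}\) so that this is at most \(\delta c_{0}/(2C_{0})\) for \(\lambda\le\lambda_{0}\). Since \(\Psi_{\ast}\) does not depend on \(z_{n}\), the field \(\delta\underline{Z}+\nabla G(\nabla\lu)\) belongs to \(\partial F(\lambda(\nabla\lu+Le_{n}))\). Its divergence is at least \(\delta c_{0}/(2\lvert x\rvert)\). The corresponding statement holds for \(\uu\). We now repeat the proof of (i)--(ii), adding \(Lx_{n}\) to \(g\) and to both translated barriers, and replacing \(c_{0}\) by \(\delta c_{0}\).

Every norm is a limit of crystalline norms \(\Psi_{0}\), uniformly on the unit sphere. Each of them is linear near some unit vector, which we may take as \(e_{n}\) after a rotation. Since \(\Psi_{0}+\delta\Psi_{\ast}\) is again crystalline, the last assertion follows.
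\end{proof}

\subsection{Linked norms and the proof of Theorem \ref{Thm examples}}\label{Subsect examples}
\begin{proof}[Proof of Theorem \ref{Thm examples}]
By Theorem \ref{Thm main}, it suffices to verify Definition \ref{Def linked}, with \(\dim S=n-4\) in the cases (a) and (b). Let \(e_{1},\,\dots,\,e_{n}\) be the standard basis.

In the case (a), and also for the function \(\Psi_{\ast}\) on \(\R^{n}\), we set
\[(h_{1},\,h_{2},\,h_{3})\coloneqq(e_{1},\,e_{2},\,-e_{1}-e_{2}),\qquad(\xi_{1},\,\xi_{2},\,\xi_{3})\coloneqq(e_{1}-e_{2},\,e_{2},\,-e_{1}).\]
We define \(h_{j}^{\prime},\,\xi_{j}^{\prime}\) by the same formulas, with \(e_{3},\,e_{4}\) in place of \(e_{1},\,e_{2}\). In the case (b), we set
\[(h_{1},\,h_{2},\,h_{3})\coloneqq(e_{1},\,e_{2},\,e_{3}),\qquad\xi_{i}\coloneqq h_{i}-h_{i+1},\]
and define \(h_{j}^{\prime},\,\xi_{j}^{\prime}\) likewise from \(e_{4},\,e_{5},\,e_{6}\). In both cases
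\begin{equation}\label{pairing}
\ip{h_{i}}{\xi_{i}}=1,\qquad\ip{h_{i+1}}{\xi_{i}}=-1,\qquad\ip{h_{i-1}}{\xi_{i}}=0.
\end{equation}
The same identities hold for the primed vectors, and these are orthogonal to the unprimed ones. The set \(\W\) consists of \(\pm h_{i},\,\pm h_{j}^{\prime}\), and possibly of further vectors orthogonal to all \(\xi_{i},\,\xi_{j}^{\prime}\). We put
\[a_{i}^{+}\coloneqq h_{i},\quad a_{i}^{-}\coloneqq-h_{i+1},\quad b_{j}^{+}\coloneqq h_{j}^{\prime},\quad b_{j}^{-}\coloneqq-h_{j+1}^{\prime},\quad P_{ij}\coloneqq\xi_{i}+\xi_{j}^{\prime}.\]
Then (\ref{pairing}) gives \(\Psi(P_{ij})=1\) and (\ref{L1}). It also gives \(\ip{h_{i}+h_{i+1}}{\xi_{i\pm 1}}=\pm 1\) and its primed version, which prove (\ref{L2}). Since \(\sum_{i}\xi_{i}=\sum_{j}\xi_{j}^{\prime}=0\), the span of the points \(P_{ij}\) is the four-dimensional space spanned by \(\xi_{1},\,\xi_{2},\,\xi_{1}^{\prime},\,\xi_{2}^{\prime}\).

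In the case (c), we have \(\W=\{\pm a_{1},\,\dots,\,\pm a_{N}\}\). Outside a proper algebraic subset, the following two conditions hold. Any \(n\) of the vectors \(a_{k}\) are linearly independent, and no \(n+1\) vectors \(\pm a_{k}\) with distinct indices lie on an affine hyperplane. Let \(z_{0}\) be a vertex of the polytope \(\{\Psi\le 1\}\). The set \(\W(z_{0})\) spans \(\R^{n}\) and lies on the hyperplane \(\ip{\,\cdot}{z_{0}}=1\), so it is a basis. Since \(n\ge 12\), we can choose twelve of its elements and name them \(a_{i}^{\pm},\,b_{j}^{\pm}\). We define \(y_{ij}\in\R^{n}\) by
\[\ip{a}{y_{ij}}=\begin{cases}
0&\textrm{if }a\in\{a_{i}^{+},\,a_{i}^{-},\,b_{j}^{+},\,b_{j}^{-}\},\\
-2&\textrm{if }a\in\{a_{i+1}^{+},\,a_{i-1}^{-},\,b_{j+1}^{+},\,b_{j-1}^{-}\},\\
-1&\textrm{for all other }a\in\W(z_{0}),
\end{cases}\]
and set \(P_{ij}\coloneqq z_{0}+sy_{ij}\). For small \(s>0\) we have \(\W(P_{ij})\subset\W(z_{0})\), and (\ref{L1}) follows. Moreover
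\[\ip{a_{i}^{+}-a_{i}^{-}}{P_{i\pm 1,\,j}}=\ip{b_{j}^{+}-b_{j}^{-}}{P_{i,\,j\pm 1}}=\pm s,\]
which gives (\ref{L2}).
\end{proof}

\begin{remark}\label{Rmk scope}\upshape
In all the examples above, the four vectors in (\ref{L1}) are linearly independent, and the remaining conditions are strict inequalities. Hence these norms stay linked under small displacements of the vectors in \(\W\).

On the other hand, (\ref{dimension}) shows that no norm on \(\R^{3}\) is linked. Neither is \(\sum_{k}\lvert z_{k}\rvert\), in any dimension. Indeed, Lemma \ref{Lem lens} and (\ref{L1}) make the segments \([a_{i}^{-},\,a_{i}^{+}]\) and \([b_{j}^{-},\,b_{j}^{+}]\) opposite edges of a square face of the cube. All six segments would then be parallel, which contradicts (\ref{L2}).
\end{remark}

\section{Local Lipschitz bounds and partial regularity}\label{Sect positive}
In this section \(\Psi\) is any norm with \(\Psi(z)\le\beta\lvert z\rvert\), and \(u\) is a weak solution to (\ref{general eq}). By the H\"{o}lder inequality we may assume \(q<\infty\). We fix an open ball \(U=B_{R}\Subset\Omega\) with \(R\le 1\).

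\subsection{Approximation scheme}
Let \(\varphi_{\epsilon}\) (\(0<\epsilon\le 1\)) be the standard radial mollifier. We set
\[\Psi^{\epsilon}\coloneqq\varphi_{\epsilon}\ast\max\left\{\,\Psi,\,2\beta\lvert\,\cdot\,\rvert-\epsilon^{-1}\right\},\qquad F^{\epsilon}\coloneqq\Psi^{\epsilon}+\varphi_{\epsilon}\ast E_{p},\qquad f^{\epsilon}\coloneqq\varphi_{\epsilon}\ast(f{\mathbf 1}_{U}).\]
Then \(F\le F^{\epsilon}\le C(1+\lvert z\rvert^{p})\), and \(F^{\epsilon}\to F\) pointwise. The function \(\Psi^{\epsilon}\) is convex and \(2\beta\)-Lipschitz. Hence (\ref{Ep}) gives
\begin{equation}\label{structure}
\lvert\nabla F^{\epsilon}(z)\rvert\le C(1+\lvert z\rvert)^{p-1},\qquad\ip{\nabla^{2}F^{\epsilon}(z)\zeta}{\zeta}\ge c\left(\epsilon^{2}+\lvert z\rvert^{2}\right)^{p/2-1}\lvert\zeta\rvert^{2},
\end{equation}
with constants independent of \(\epsilon\). The maximum in the definition of \(\Psi^{\epsilon}\) equals \(2\beta\lvert z\rvert-\epsilon^{-1}\) for large \(\lvert z\rvert\). Thus we also have \(\lvert\nabla^{2}F^{\epsilon}(z)\rvert\le C(\epsilon)(1+\lvert z\rvert)^{p-2}\).

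Let \(u^{\epsilon}\) minimize \(\int_{U}[F^{\epsilon}(\nabla v)-f^{\epsilon}v]\,dx\) over \(u+W_{0}^{1,\,p}(U)\). By the classical theory for smooth integrands with standard growth \cite[Chapters IV and V]{LU}, we have \(u^{\epsilon}\in C^{\infty}(U)\) and
\[-\divx\nabla F^{\epsilon}(\nabla u^{\epsilon})=f^{\epsilon}\quad\textrm{in }U.\]
Lemma \ref{Lem convergence} in Appendix shows that \(\nabla u^{\epsilon}\to\nabla u\) in \(L^{p}(U)\).

\subsection{De Giorgi's truncation}
For \(k<l\), we write \(T_{k,\,l}(s)\coloneqq\min\{(s-k)_{+},\,l-k\}\).
\begin{proposition}\label{Prop De Giorgi}
Let \(B_{r}(y)\Subset U\), let \(e\) be a unit vector, and let \(k<l\) with \(0\notin[k,\,l]\). Assume that
\begin{equation}\label{choice of L}
L\ge\max\left\{\,1,\,\lVert f\rVert_{L^{q}(U)}^{1/(p-1)},\,\sup_{B_{r}(y)}\lvert\nabla u^{\epsilon}\rvert\,\right\},
\end{equation}
and set \(v\coloneqq\partial_{e}u^{\epsilon}/L\). There are \(C,\,\nu>0\), depending only on \(n,\,p,\,q,\,\beta,\,c_{1},\,c_{2},\,k,\,l\), such that
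\begin{equation}\label{energy}
\int_{B_{r/2}(y)}\lvert\nabla T_{k,\,l}(v)\rvert^{2}\,dx\le Cr^{n-2},
\end{equation}
\begin{equation}\label{density}
\Ln(\{v>k\}\cap B_{r}(y))\le\nu r^{n}\quad\Longrightarrow\quad v\le l\textrm{ in }B_{r/2}(y).
\end{equation}
\end{proposition}
\begin{proof}
We regard \(v\), \(\sigma\coloneqq L^{1-p}\nabla F^{\epsilon}(\nabla u^{\epsilon})\) and \(h\coloneqq rL^{1-p}f^{\epsilon}\) as functions of \((x-y)/r\in B_{1}\). By (\ref{structure})--(\ref{choice of L}), in this variable we have
\[-\divx\sigma=h,\qquad\lvert\sigma\rvert\le C,\qquad\lVert h\rVert_{L^{q}(B_{1})}\le 1.\]
On the set \(\{k<v<l\}\), the modulus \(\lvert\nabla u^{\epsilon}\rvert\) is comparable to \(L\). Since \(\partial_{e}\sigma=L^{2-p}\nabla^{2}F^{\epsilon}(\nabla u^{\epsilon})\nabla v\), we have \(\ip{\partial_{e}\sigma}{\nabla v}\ge c\lvert\nabla v\rvert^{2}\) on this set.

Let \(k\le k^{\prime}<l^{\prime}\le l\) and \(1/2\le s<t\le 1\). We write \(w\coloneqq T_{k^{\prime},\,l^{\prime}}(v)\) and \(A(k^{\prime},\,t)\coloneqq\{v>k^{\prime}\}\cap B_{t}\). Take \(\eta\in C_{c}^{\infty}(B_{t},\,[0,\,1])\) with \(\eta=1\) in \(B_{s}\) and \(\lvert\nabla\eta\rvert^{2}+\lvert\nabla^{2}\eta\rvert\le C(t-s)^{-2}\). We differentiate the equation in the direction \(e\), and test it with \(\eta^{2}w\). In the term containing \(\nabla\eta^{2}\), we integrate by parts once more, so that no upper bound on \(\nabla^{2}F^{\epsilon}\) is needed. This gives
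\[c\int\eta^{2}\lvert\nabla w\rvert^{2}\,dx\le\int\eta^{2}\ip{\partial_{e}\sigma}{\nabla w}\,dx=\int\ip{\sigma}{\partial_{e}(w\nabla\eta^{2})}\,dx-\int h\,\partial_{e}(\eta^{2}w)\,dx.\]
The functions \(\sigma\) and \(w\) are bounded. By the Young inequality and the H\"{o}lder inequality,
\[\int\lvert\nabla(\eta w)\rvert^{2}\,dx\le C\int_{A(k^{\prime},\,t)}\left(\frac{1}{(t-s)^{2}}+h^{2}\right)dx\le\frac{C}{(t-s)^{2}}\Ln(A(k^{\prime},\,t))^{1-2/q}.\]
This contains (\ref{energy}). The embedding \(W_{0}^{1,\,1}\hookrightarrow L^{n/(n-1)}\) and the Cauchy--Schwarz inequality now yield
\[(l^{\prime}-k^{\prime})\Ln(A(l^{\prime},\,s))^{1-1/n}\le C\int\lvert\nabla(\eta w)\rvert\,dx\le\frac{C}{t-s}\Ln(A(k^{\prime},\,t))^{1-1/q}.\]
Hence the numbers \(Y_{m}\coloneqq\Ln\left(A(l-2^{-m}(l-k),\,(1+2^{-m})/2)\right)\) satisfy
\[Y_{m+1}\le C\,16^{m}Y_{m}^{1+\alpha},\qquad 1+\alpha\coloneqq\frac{1-1/q}{1-1/n}>1.\]
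If \(Y_{0}\le\nu\coloneqq C^{-1/\alpha}16^{-1/\alpha^{2}}\), then \(Y_{m}\le 16^{-m/\alpha}\nu\) by induction. Thus \(Y_{m}\to 0\), which proves (\ref{density}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm positive}]
Let \(\theta R\le s<t\le(1+\theta)R/2\) and \(y\in B_{s}\). We apply (\ref{density}) with \(r=t-s\), \(k=1/4\), \(l=1/2\) and
\[L\coloneqq\sup_{B_{t}}\lvert\nabla u^{\epsilon}\rvert+1+\lVert f\rVert_{L^{q}(U)}^{1/(p-1)}+4(\nu r^{n})^{-1/p}\lVert\nabla u^{\epsilon}\rVert_{L^{p}(U)}.\]
Its hypothesis holds for every \(e\) by the Chebyshev inequality. Therefore \(\sup_{B_{s}}\lvert\nabla u^{\epsilon}\rvert\le L/2\). The iteration lemma \cite[Chapter V, Lemma 3.1]{Giaquinta} absorbs the term \(\frac{1}{2}\sup_{B_{t}}\lvert\nabla u^{\epsilon}\rvert\), and gives (\ref{Lipschitz}) for \(u^{\epsilon}\). Letting \(\epsilon\to 0\), we obtain (\ref{Lipschitz}) for \(u\).

We can now fix one number \(L\) that satisfies (\ref{choice of L}) for all small \(\epsilon\) and all balls in \(B_{R/2}\). Let \(v\coloneqq\partial_{e}u/L\). By (\ref{energy}), we have \(T_{k,\,l}(v)\in W_{\mathrm{loc}}^{1,\,2}(B_{R/2})\) whenever \(0\notin[k,\,l]\). Since \(\nabla u^{\epsilon}\to\nabla u\) a.e. along a sequence, (\ref{density}) passes to the limit in the form
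\begin{equation}\label{density limit}
\Ln(\{v\ge k\}\cap B_{r}(y))<\nu r^{n}\quad\Longrightarrow\quad v\le l\textrm{ a.e. in }B_{r/2}(y).
\end{equation}

Let \(y\in\Sigma(u)\cap B_{R/2}\). For some coordinate direction \(e\), there are rational numbers \(k^{\prime},\,k,\,l,\,l^{\prime}\) with \(0\notin[k^{\prime},\,l^{\prime}]\) and
\[\lim_{r\to 0}\,\essinf_{B_{r}(y)}v<k^{\prime}<k<l<l^{\prime}<\lim_{r\to 0}\,\esssup_{B_{r}(y)}v.\]
We use (\ref{density limit}) for \(e\) with the levels \(l<l^{\prime}\), and for \(-e\) with the levels \(-k<-k^{\prime}\). Both conclusions are false. Hence each of the sets \(\{v\ge l\}\) and \(\{v\le k\}\) fills a fixed positive fraction of every small ball \(B_{r}(y)\). By the Poincar\'{e} inequality,
\[\liminf_{r\to 0}\,r^{2-n}\int_{B_{r}(y)}\lvert\nabla T_{k,\,l}(v)\rvert^{2}\,dx>0.\]
For fixed \(e,\,k,\,l\), the set of such points \(y\) is \({\mathcal H}^{n-2}\)-null, because the integrand is locally integrable \cite[Section 2.4.3]{EG}. There are countably many choices of \(e,\,k,\,l\), and countably many balls \(B_{R/2}\) cover \(\Omega\). Thus \({\mathcal H}^{n-2}(\Sigma(u))=0\). For \(n=2\), this means that \(\Sigma(u)\) is empty, and so \(u\in C^{1}(\Omega)\).
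\end{proof}

\appendix
\section{Elementary proofs of two lemmas}
Both lemmas are standard, and we prove them for completeness.
\subsection{Support functions of intersections of balls}
\begin{lemma}\label{Lem support}
Let \(H\subset\R^{n}\) be a linear subspace with orthogonal projection \(\pi\). Let \(A\) be a nonempty intersection of closed balls of \(H\) with radii at most \(R\), and set \(\mu(x)\coloneqq\min_{z\in A}\ip{z}{x}\). If \(\pi x\neq 0\), then the minimum is attained at a single point, which equals \(\nabla\mu(x)\). Moreover, \(\nabla\mu\) is locally Lipschitz in \(\{\pi x\neq 0\}\), and \(\lvert\nabla^{2}\mu(x)\rvert\le C(n)R/\lvert\pi x\rvert\) a.e.
\end{lemma}
\begin{proof}
Let \(z,\,z^{\prime}\in A\). By the parallelogram law, \(A\) contains the ball of \(H\) with center \((z+z^{\prime})/2\) and radius \(\lvert z-z^{\prime}\rvert^{2}/(8R)\). If \(z\) minimizes \(\ip{\,\cdot}{e}\) over \(A\) for a unit vector \(e\in H\), it follows that
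\[\ip{z^{\prime}-z}{e}\ge\frac{\lvert z-z^{\prime}\rvert^{2}}{4R}.\]
Suppose that \(z^{\prime}\) is a minimizer for a unit vector \(e^{\prime}\in H\). Adding the two corresponding inequalities, we get \(\lvert z-z^{\prime}\rvert\le 2R\lvert e-e^{\prime}\rvert\). Thus the minimizer is unique, and is a \(2R\)-Lipschitz function of \(\pi x/\lvert\pi x\rvert\). The minimizers are exactly the supergradients of the concave function \(\mu\), so the assertions follow.
\end{proof}

\subsection{Convergence of minimizers}
\begin{lemma}\label{Lem convergence}
In the setting of Section \ref{Sect positive}, \(\nabla u^{\epsilon}\to\nabla u\) in \(L^{p}(U)\) as \(\epsilon\to 0\).
\end{lemma}
\begin{proof}
By \(F\le F^{\epsilon}\) and the minimality of \(u^{\epsilon}\),
\[\int_{U}F(\nabla u^{\epsilon})\,dx\le\int_{U}F^{\epsilon}(\nabla u)\,dx+\int_{U}f^{\epsilon}(u^{\epsilon}-u)\,dx.\]
Since \(F(z)\ge c\lvert z\rvert^{p}\) and \(W_{0}^{1,\,p}(U)\hookrightarrow L^{q^{\prime}}(U)\), the functions \(u^{\epsilon}\) are bounded in \(W^{1,\,p}(U)\). We have \(f^{\epsilon}\to f\) in \(L^{q}(U)\), and \(F^{\epsilon}(\nabla u)\to F(\nabla u)\) in \(L^{1}(U)\). Therefore
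\[\limsup_{\epsilon\to 0}\int_{U}\left[F(\nabla u^{\epsilon})-F(\nabla u)-f(u^{\epsilon}-u)\right]dx\le 0.\]
By (\ref{weak form}), the subgradient inequality for \(\Psi\) and (\ref{Ep}), this integral is at least
\[c\int_{U}\left(\lvert\nabla u^{\epsilon}\rvert+\lvert\nabla u\rvert\right)^{p-2}\lvert\nabla u^{\epsilon}-\nabla u\rvert^{2}\,dx.\]
The conclusion follows at once for \(p\ge 2\), and by the H\"{o}lder inequality for \(1<p<2\).
\end{proof}

\end{document}
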